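# Minimal isometric immersions in every dimension and codimension: finiteness, continuation and moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimal isometric immersions of any connected Riemannian manifold into any other depend on finitely many constants, with a bound depending only on the two dimensions. The same holds for isometric immersions with parallel mean curvature and for harmonic maps with prescribed energy density. For Euclidean and spherical targets we prove two further results. A local minimal isometric immersion of a simply connected analytic manifold extends globally, and the moduli space is a compact semialgebraic set. No compactness, symmetry, curvature or codimension hypothesis is made.

## 1. Introduction

### Previous results

Ivey and Landsberg [IL] begin their study of minimal isometric immersions from a theorem of Calabi: a minimal surface in $\mathbb R^N$ has only "constants' worth" of minimal isometric deformations, "but never any functions' worth". They observe that in higher dimensions "almost nothing is known" beyond the restrictions coming from the Gauss equations and from isometric embedding alone; see also [CO].

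To my knowledge, finiteness has been established only under special hypotheses.

* **Complex structure.** Calabi's theorem [C2, La] rests on his rigidity theorem for holomorphic isometric immersions [C1]. The method extends to Kähler manifolds in Euclidean space [DG]. For surfaces in spheres see [Br, DV].
* **Closed manifolds in spheres.** Here the coordinates lie in a finite-dimensional eigenspace [Ta]. This underlies the do Carmo–Wallach theory [dCW] and recent work such as [LWX, Zh]. The argument does not apply locally.
* **Special metrics or low codimension.** See [Mo, BDJ]. Theorem D of [IL] proves finiteness for quasi-$\kappa$-curved metrics in a space form of dimension $2n-1$, both for minimal immersions and for those with parallel mean curvature.

Continuation of local immersions is known for holomorphic isometric immersions [C1], and for minimal immersions into spheres of pieces of round spheres [Wa] and of flat surfaces [Br].

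### New results

All maps are smooth, and spaces of maps carry the $C^\infty_{\rm loc}$ topology.

**Theorem A (finiteness).** *For all $n,N$ there are integers $m(n,N)$ and $d(n,N)$ with the following property. Let $(M^n,g)$ and $(X^N,h)$ be smooth Riemannian manifolds, with $M$ connected. Let $\mathcal S$ be one of the following sets of maps $M\to X$:*

* *(a) the minimal isometric immersions;*
* *(b) the isometric immersions with parallel mean curvature vector;*
* *(c) the harmonic maps with a prescribed energy density $|df|^2=e$.*

*Then:*

1. *Each $f\in\mathcal S$ is determined within $\mathcal S$ by a finite jet at any given point.*
2. *For each $f$, the jet of order $m(n,N)$ suffices at every point of an open dense subset of $M$.*
3. *Every compact subset of $\mathcal S$ has covering dimension at most $d(n,N)$. In particular, an injective continuous family in $\mathcal S$ has at most $d(n,N)$ parameters.*

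**Theorem B (continuation).** *Let $M$ be a connected, simply connected, real-analytic Riemannian manifold. Let $X$ be a real Hilbert space, of finite or infinite dimension, or a round sphere in one. Every minimal isometric immersion of a nonempty connected open subset of $M$ into $X$ extends uniquely to a minimal isometric immersion of $M$. More generally, every real formal power series solution at one point is the Taylor series of such a global immersion.*

**Theorem C (moduli).** *Let $M^n$ be a connected, simply connected Riemannian manifold, let $X$ be $\mathbb R^N$ or a round $S^N$, and fix $x_0\in M$. For some $k$, the Gram matrix of the $k$-jet at $x_0$ maps the space of congruence classes of minimal isometric immersions $M\to X$ homeomorphically onto a compact semialgebraic set of dimension at most $d(n,N)$. In the Euclidean case we normalize $f(x_0)=0$.*

The moduli space is therefore a finite polyhedron. It has finitely many components, and it is either finite or contains an arc.

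Theorem B turns global obstructions into local ones, valid in every codimension.

**Corollary D.** *Let $M^n$ be a closed connected analytic Riemannian manifold with finite fundamental group. No nonempty open subset of $M$ has a minimal isometric immersion into a Euclidean or Hilbert space. If one has such an immersion into a sphere of curvature $c$, then $nc$ is an eigenvalue of $-\Delta$ on the universal cover.*

### The role of positivity

Theorem A is a real phenomenon. For every harmonic function $u$, the map $x\mapsto(x,u,iu)$ solves the complexified equations for flat $\mathbb R^n$. Likewise $x\mapsto(x,u,u)$ solves the equations in Lorentz space. Even over $\mathbb R$, the linearized problem along a plane has infinite-dimensional kernel.

The mechanism is simplest in $\mathbb R^N$. If $f$ and $f+\phi$ are both minimal and isometric, then
$$\Delta\phi=0,\qquad |d\phi|^2=-2\langle df,d\phi\rangle .$$
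There is a scalar operator $P=\Delta^m+(\text{lower order})$, depending only on $f$, which kills the right side for every harmonic $\phi$. But a nonnegative solution of $Pw=0$ cannot vanish to finite order $\ge 2m$.

The exceptional set in Theorem A(2) is necessary. Let $G:\mathbb C\to\mathbb C^3$ be a holomorphic null curve vanishing to order $k$ at $0$. The minimal surfaces $(z,\operatorname{Re}(e^{i\theta}G))$ in $\mathbb R^5$ are isometric and share their $(k-1)$-jet at $0$.

The bounds $m,d$ come from a compactness argument and are not explicit. Hyperbolic targets are covered by Theorem A, but not by Theorems B and C.

## 2. Two algebraic lemmas

Let $R$ be a commutative ring with commuting derivations $\partial_1,\dots,\partial_n$. Let $\mathcal D$ be the ring of formal operators $\sum r_\alpha\partial^\alpha$, and let $\mathcal D_k$ consist of those of order at most $k$. A *system of size $q$* over $R$ consists of:

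* an operator $\Delta\in\mathcal D_2$;
* a $q\times q$ matrix $L$ such that $L-\Delta I$ has entries in $\mathcal D_1$;
* a row $\ell\in\mathcal D_1^q$.

For $m\ge1$, an *$m$-certificate* is a pair $P\in\mathcal D$, $Q\in\mathcal D^q$ with
$$P\ell=QL,\qquad P-\Delta^m\in\mathcal D_{2m-1}.\tag{1}$$
Left multiplication by $\Delta$ turns an $m$-certificate into an $(m+1)$-certificate.

In our applications the second-order symbol of $\Delta$ is not a zero divisor, so $Q$ has order at most $2m-1$. Then (1) is a **finite linear algebraic system** for the coefficients of $P-\Delta^m$ and $Q$. Its entries are polynomials in the coefficients of $\Delta,L,\ell$ and their derivatives.

**Lemma 1.** *(i) If $R$ is Noetherian, every system has a certificate.*

*(ii) There is $m_0(n,q)$ such that every system of size $q$ over a field has an $m_0$-certificate.*

Part (i) is a form of the standard fact that the characteristic variety of a submodule lies in that of the module [Bj].

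*Proof.* (i) Consider the left module $\mathcal D^q/\mathcal D^qL$. Let $F_k$ be the image of $\mathcal D_k^q$, with $F_{-1}=0$, and let $v\in F_1$ be the class of $\ell$.

For a row $A$ of order at most $k$, the row $\Delta A-AL$ has order at most $k+1$. Hence $\Delta F_k\subset F_{k+1}$, and so
$$\Delta^m v\in F_{m+1}.$$

The graded module $\bigoplus F_k/F_{k-1}$ is finitely generated over the Noetherian ring $R[\xi_1,\dots,\xi_n]$. So is its submodule $\bigoplus(\mathcal Dv\cap F_k)/(\mathcal Dv\cap F_{k-1})$. Choose homogeneous generators of the submodule, represented by $A_iv\in F_{k_i}$. Let $c\ge0$ bound the orders of the $A_i$.

Modulo $\mathcal Dv\cap F_{k-1}$, every element of $\mathcal Dv\cap F_k$ equals $\sum B_iA_iv$ with $B_i\in\mathcal D_{k-k_i}$. By induction on $k$,
$$\mathcal Dv\cap F_k\subset\mathcal D_{k+c}\,v.$$
For $m=c+2$ this gives $\Delta^mv\in\mathcal D_{2m-1}v$, which is (1).

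(ii) Suppose that for every $j$ some system over a differential field $K_j$ has no $j$-certificate. A nonprincipal ultraproduct of these is a system over a differential field. By (i) it has an $m$-certificate for some $m$. This amounts to finitely many polynomial identities, which therefore hold in $K_j$ for infinitely many $j$. Taking $j\ge m$ gives a contradiction. ∎

Write $\mathfrak m$ for the maximal ideal of $K[[x]]=K[[x_1,\dots,x_n]]$.

**Lemma 2.** *Let $K$ be an ordered field, and let $(\Delta,L,\ell)$ be a system over $K[[x]]$ with an $m$-certificate. Assume the second-order symbol of $\Delta$ at $0$ is positive definite. Let $\beta$ be a positive definite quadratic form on $K^{nq}$. Suppose $\phi\in K[[x]]^q$ vanishes to order exactly $k$, with $2\le k<\infty$, and*
$$L\phi\equiv0 \pmod{\mathfrak m^{2k-2}},\qquad \ell\phi+\beta(\partial\phi)\equiv0\pmod{\mathfrak m^{2k-1}}.\tag{2}$$
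*Then $k\le m$.*

*Proof.* Pass to the real closure of $K$ and change coordinates linearly. We may then assume that the second-order part of $\Delta$ at $0$ is $\Delta_0=\sum\partial_a^2$, and that $\beta$ is a sum of squares of $nq$ independent linear forms.

The operator $\Delta_0$ maps homogeneous polynomials of degree $r+2$ onto those of degree $r$. Solving degree by degree, we find $\psi\equiv0\pmod{\mathfrak m^{2k}}$ with $L\psi=L\phi$. Put $w=-\ell(\phi-\psi)$. By (1) and (2),
$$Pw=0,\qquad w\equiv\beta(\partial\phi_k)\pmod{\mathfrak m^{2k-1}},$$
where $\phi_k\neq0$ is the leading homogeneous part of $\phi$.

Suppose $k>m$. Evaluating $\Delta^{k-1-m}Pw=0$ at the origin gives
$$\Delta_0^{k-1}\beta(\partial\phi_k)=0.\tag{3}$$

For a real homogeneous polynomial $p$ of degree $2r$, the number $\Delta_0^rp$ is a fixed positive multiple of the mean of $p$ on the unit sphere. Thus $u\mapsto\Delta_0^r(u^2)$ is a positive definite quadratic form on homogeneous polynomials of degree $r$. It has rational coefficients, so it is positive definite over every ordered field.

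Now $\beta(\partial\phi_k)$ is a sum of squares of homogeneous polynomials of degree $k-1$, not all zero. This contradicts (3). ∎

## 3. Proof of Theorem A

### Reduction to one type of system

We claim that, in charts of $M$ and $X$, each $f\in\mathcal S$ gives a solution $U$, with values in $\mathbb R^q$, of a fixed smooth system
$$\Delta U=B(x,U,\partial U),\qquad \Phi(x,U,\partial U)=0.\tag{4}$$
Here $\Delta$ is the Laplacian of $g$ acting on components, $q$ depends only on $n,N$, and the Hessian of $\Phi$ in the variables $\partial U$ is positive definite.

In case (c), take $U=f$, the harmonic map equation, and
$$\Phi=g^{ab}h_{ij}(U)\,\partial_aU^i\partial_bU^j-e.$$
In case (a) use the same system with $e=n$.

In case (b), take $U=(f,p,H)$, where $p=df$ and $H=\operatorname{tr}\nabla df$. The covariant derivatives $\nabla p,\nabla H$ differ from $\partial p,\partial H$ by functions of $(x,U)$. The rough Laplacians differ from the componentwise ones by functions of $(x,U,\partial U)$.

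The Ricci identity, the parallelism of $H$, and the Gauss equation give, respectively,
$$\nabla^a\nabla_ap=\nabla H+E_1(x,U),\qquad \nabla_aH=-\langle\nabla_ap_b,H\rangle p^b,\qquad |\nabla p|^2=E_2(x,U).$$
The functions $E_1,E_2$ are determined by $g$ and $h$.

The definition of $H$ expresses $\Delta f$ as a function of $(x,U)$. The first identity expresses $\Delta p$ as a function of $(x,U,\partial U)$. Taking the divergence of the second identity and substituting the first does the same for $\Delta H$. Finally put
$$\Phi=|\partial f-p|^2+|\nabla p|^2+\big|\nabla H+\langle\nabla p_b,H\rangle p^b\big|^2-E_2 .$$
This vanishes on solutions. Its quadratic part in $\partial U$ is the squared norm of an invertible triangular linear expression in $(\partial f,\partial p,\partial H)$, so it is positive definite.

In all cases the $(r+2)$-jet of $f$ determines the $r$-jet of $U$.

### Part 1

Fix $f$, and let $L$ and $\ell$ be the linearizations at $U$ of the two equations (4). Center the coordinates at the given point and take Taylor series. By Lemma 1(i), there is an $m$-certificate over $\mathbb R[[x]]$ for some $m$.

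Let $f'\in\mathcal S$ have the same $(m+2)$-jet, and put $\phi=U'-U$. Suppose $\phi$ vanishes to finite order $k$. Then $k\ge m+1\geq2$. Taylor's formula gives
$$L\phi=O(|\phi|^2+|\partial\phi|^2),$$
$$\ell\phi+\beta(\partial\phi)=O\big(|x||\partial\phi|^2+|\phi||\partial\phi|+|\phi|^2+|\partial\phi|^3\big),$$
where $\beta$ is half the Hessian of $\Phi$ in $\partial U$, evaluated at the $1$-jet of $U$ at $0$. Since $3k-3\ge2k-1$, these estimates imply (2). This contradicts Lemma 2.

So $\phi$ vanishes to infinite order. It also satisfies $|\Delta\phi|\le C(|\phi|+|\partial\phi|)$. Aronszajn's theorem [Ar] says that a vector-valued function with these two properties vanishes near the point.

The set where $f$ and $f'$ have the same infinite jet is thus nonempty, closed and open. Hence $f'=f$.

### Part 2

Work on a coordinate ball that $f$ maps into a chart. The coefficients of $\Delta,L,\ell$ and all their derivatives generate a countable $\mathbb Q$-algebra $\mathcal A$ of smooth functions.

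The boundary of the zero set of each $a\in\mathcal A$ is closed and nowhere dense. By Baire's theorem, a dense set of points avoids all these boundaries. At such a point the germ of each $a\in\mathcal A$ is zero or a unit. The quotients of these germs therefore form a differential field of smooth germs.

Lemma 1(ii) gives an $m_0(n,q)$-certificate with smooth coefficients on a neighbourhood of the point. By the proof of Part 1, the $(m_0+2)$-jet at any point of that neighbourhood determines $f$. Let $m(n,N)$ be the largest value of $m_0+2$ over the three cases.

### Part 3

Write the linear system for an $m_0$-certificate as $A(f,x)y=b(f,x)$. Its entries depend continuously on a finite jet of $f$ at $x$.

Choose countable atlases of $M$ and $X$. In each chart of $M$ choose a countable base of relatively compact balls $\Omega$, with centers $x_\Omega$. For a chart $W$ of $X$ and an integer $r$, let $\mathcal S(\Omega,W,r)$ consist of those $f\in\mathcal S$ with
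$$f(\overline\Omega)\subset W,\qquad \operatorname{rank}[A\,|\,b]\le r\ \text{ on }\Omega,\qquad \operatorname{rank}A(f,x_\Omega)\ge r.$$

These countably many sets are locally closed. They cover $\mathcal S$: by Part 2 the system is solvable on some open set, and $A$ has constant rank on a smaller one.

If $f\in\mathcal S(\Omega,W,r)$, both ranks equal $r$ near $x_\Omega$. Cramer's rule then gives a smooth certificate there. So the jet of order $m(n,N)$ at $x_\Omega$ is a continuous injection of $\mathcal S(\Omega,W,r)$ into $\mathbb R^d$, where
$$d=N\binom{n+m(n,N)}{n}.$$

A locally closed subset of a compact metric space is $\sigma$-compact. Thus a compact subset of $\mathcal S$ is a countable union of compact sets that embed in $\mathbb R^d$. By the countable sum theorem for closed sets [HW], it has dimension at most $d$. ∎

## 4. Proof of Theorem B

Let $\mathbb E$ be a real Hilbert space. Let $X=\mathbb E$ if $c=0$, and let $X$ be the sphere of curvature $c$ centered at $0$ if $c>0$. The minimal isometric immersions into $X$ are the solutions of
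$$\Delta f=-ncf,\qquad \langle\partial_af,\partial_bf\rangle=g_{ab},\qquad |f|^2=1/c\ \text{ if }c>0\tag{5}$$
(see [Ta]). In both cases $\Delta|f|^2$ is constant.

**Proposition 3.** *Let $(M,g)$ be analytic, $Z\subset M$ compact, and $\lambda,\kappa\in\mathbb R$. There is $r_0>0$ such that every $\mathbb E$-valued formal power series $f$ at a point $x_0\in Z$ satisfying*
$$\Delta f=-\lambda f,\qquad \Delta|f|^2=\kappa$$
*is the Taylor series of an analytic map on the ball $B(x_0,r_0)$.*

To bound the derivatives of order $k$, we write $(1+\frac{\varepsilon^2}2\Delta)^k|f|^2$ as a sum of squares, with $\varepsilon$ comparable to $1/k$. This requires completing a square $k$ times. The coefficient matrices stay bounded because they nearly commute.

We control them by the classical method of majorants, refined to record the tensor factors on which a matrix acts. This bookkeeping is borrowed from the theory of quantum spin systems; compare [ADHH].

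*Proof.* Repeated indices $a,p,r$ are summed from $1$ to $n$.

**Step 0: the data.** Choose analytic coordinates centered at $x_0$ and an analytic orthonormal frame $e_1,\dots,e_n$. Write
$$[e_a,e_p]=\gamma_{ap}^re_r,\qquad[\tfrac12\Delta,e_a]=\rho_a^{pr}e_pe_r+\sigma_a^re_r.$$
The *data* are $\lambda,\gamma,\rho,\sigma$, the coordinate coefficients of $\Delta$ and of the $e_a$, and the coefficients expressing the $\partial_a$ in the frame.

After dilating the coordinates, the data are holomorphic and bounded on the polydisc of radius $2$. This can be arranged uniformly for $x_0\in Z$. Constants denoted by $C,C_1,C_2$ depend only on $n$ and these bounds.

Fix $k\ge1$. A small $\delta\in(0,\frac12]$ will be chosen independently of $k$. Put
$$\eta=\frac1{2k},\qquad\varepsilon=\delta^2\eta,\qquad D_a=\varepsilon e_a,\qquad\mathcal L=\frac{\varepsilon^2}2\Delta .$$
Then $\mathcal L(uv)=(\mathcal Lu)v+u\,\mathcal Lv+D_au\,D_av$.

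**Step 1: majorants.** Write $\ll$ for coefficientwise inequality, and let
$$\omega(z)=\sum_{l\ge0}\frac{z^l}{(l+1)^3}.$$
The coefficients of $\omega'$ are comparable to $(l+1)^{-2}$. Splitting convolution sums in half gives $\omega^2\ll C\omega$ and $(\omega')^2\ll C\omega'$. Comparing coefficients, and differentiating $\omega^2\ll C\omega$, also gives
$$1\ll\omega\ll C\omega',\qquad z\omega'\ll C\omega',\qquad\omega\omega'\ll C\omega',\qquad\omega\omega''\ll C\omega''.$$

Introduce commuting variables $t_1,\dots,t_k$ with $t_i^2=t_i$. Series in $t,x$ are expanded in the monomials $t^Ix^\alpha$, where $I\subset\{1,\dots,k\}$. For $0\le j\le k$ put
$$z_j=x_1+\dots+x_n+\eta(t_1+\dots+t_j),\qquad E_j=(\mathbb R^{n+1})^{\otimes j}.$$
Since $j\eta\le\frac12$, the series $\omega^{(l)}(z_j)$ have finite nonnegative coefficients.

For $A\in\operatorname{End}(E_j)[[x]]$, write $A\prec\Psi$ if there is a decomposition $A=\sum_{I\subset\{1,\dots,j\},\,\alpha}A_{I,\alpha}x^\alpha$ such that:

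* $A_{I,\alpha}$ is an operator on the tensor factors in $I$, tensored with the identity on the others;
* the operator norm $\|A_{I,\alpha}\|$ is at most the coefficient of $t^Ix^\alpha$ in $\Psi$.

This relation respects convergent sums, products, transposition and differentiation in $x$.

For a series $\psi(z)$, write $A=O(\psi)$ if $A\prec C\psi(z_j)$, with $C$ independent of $j,k,\delta$. By Cauchy's estimates all the data are $O(\omega)$.

The key estimate is
$$A,B\prec\omega(z_j)\quad\Longrightarrow\quad[A,B]=O(\eta\,\omega').\tag{6}$$
To prove it, note that terms with disjoint sets $I$ commute. The part of $\omega(z_j)$ containing $t_i$ is
$$\omega(z_j)-\omega(z_j-\eta t_i)\ll\eta t_i\,\omega'(z_j).$$
Therefore
$$[A,B]\prec2\sum_{i\le j}\eta^2t_i\,\omega'(z_j)^2\ll2\eta z_j\,\omega'(z_j)^2\ll C\eta\,\omega'(z_j).$$

We regard operators on $E_{j+1}=E_j\otimes\mathbb R^{n+1}$ as block matrices with blocks in $\operatorname{End}(E_j)$, indexed by $0,\dots,n$. If every block is $\prec\Psi$, the whole operator is $\prec(n+1)^2t_{j+1}\Psi$.

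**Step 2: completing squares.** For $0\le j\le k$ we construct formal series $u_j$ with values in $E_j\otimes\mathbb E$, and matrices $b_0,\dots,b_n\in\operatorname{End}(E_j)[[x]]$ depending on $j$, such that
$$|u_j|^2=(1+\mathcal L)^j|f|^2,\qquad\mathcal Lu_j=b_pD_pu_j+b_0u_j,\qquad b_i\prec\delta\,\omega(z_j).\tag{7}$$
Start with $u_0=f$, $b_p=0$ and $b_0=-\varepsilon^2\lambda/2$. This satisfies (7) for small $\delta$.

Suppose (7) holds for $u=u_j$, with $j<k$. The symmetric matrix
$$w=b_0+b_0^T-b_pb_p^T$$
is $O(\delta\omega)$, so $w^l\prec(C\delta)^l\omega(z_j)$ for $l\geq1$. For small $\delta$, the binomial series define a symmetric matrix $s=(1+w)^{1/2}$ and its inverse. Both have the form $1+O(\delta\omega)$. The product rule gives
$$(1+\mathcal L)|u|^2=|su|^2+\sum_a|D_au+b_a^Tu|^2.$$

Put $v=(u,D_1u,\dots,D_nu)$, and define $u_{j+1}=Tv$ by
$$(Tv)_0=sv_0,\qquad(Tv)_a=b_a^Tv_0+v_a.$$
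This gives the first identity of (7) for $j+1$. The triangular matrix $T$ is invertible, and the blocks of $T-I$ and $T^{-1}-I$ are $O(\delta\omega)$.

Differentiating the equation for $u$ gives
$$\begin{aligned}\mathcal Lv_a={}&b_pD_pv_a+b_0v_a+(D_ab_p)v_p+(D_ab_0)v_0\\&+\varepsilon\gamma_{ap}^rb_pv_r+\varepsilon\rho_a^{pr}D_pv_r+\varepsilon^2\sigma_a^rv_r.\end{aligned}$$
Hence
$$\mathcal Lv=(b_p\otimes I+Y_p)D_pv+(b_0\otimes I+Y_0)v,$$
where all blocks of the $Y_i$ are $O(\varepsilon\omega')$.

Apply the product rule to $Tv$. We obtain $\mathcal Lu_{j+1}=b_p'D_pu_{j+1}+b_0'u_{j+1}$, where
$$\begin{aligned}b_p'-b_p\otimes I&=\big([T,b_p\otimes I]+TY_p+D_pT\big)T^{-1},\\ b_0'-b_0\otimes I&=\big([T,b_0\otimes I]+TY_0+\mathcal LT-b_p'D_pT\big)T^{-1}.\end{aligned}$$

We estimate the blocks of each term.

* The blocks of $[T,b_i\otimes I]$ are commutators of blocks of $T-I$ with $b_i$. By (6) they are $O(\delta^2\eta\,\omega')=O(\varepsilon\omega')$.
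* The blocks of $TY_i$ and $D_pT$ are $O(\varepsilon\omega')$.
* It follows that the blocks of $b_p'$ are $O(\omega')$. So those of $b_p'D_pT$ are $O(\varepsilon\omega')$.
* The blocks of $\mathcal LT$ are $O(\varepsilon\omega'+\varepsilon^2\omega'')$.

Multiplication by $T^{-1}$ preserves these bounds. Since $\varepsilon=\delta^2\eta$, we conclude that
$$b_i'\prec\delta\,\omega(z_j)+C_1\delta^2\,t_{j+1}\Big(\eta\,\omega'(z_j)+\tfrac12\eta^2\omega''(z_j)\Big).$$

Choose $\delta$ with $C_1\delta\le1$. By Taylor's formula the right side is $\ll\delta\,\omega(z_j+\eta t_{j+1})=\delta\,\omega(z_{j+1})$. This completes the induction.

**Step 3: recovering the derivatives.** Since $\Delta|f|^2=\kappa$, equation (7) gives
$$|u_j(0)|^2=|f(0)|^2+\tfrac12j\varepsilon^2\kappa\le|f(0)|^2+|\kappa|.$$

From $v=T^{-1}u_{j+1}$ we get $\varepsilon\partial_au_j=S_{a,j}u_{j+1}$, where the blocks of $S_{a,j}$ are $O(\omega)$. Set all $t_i=1$ and use $\omega\ll(1-z)^{-1}$. This yields
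$$\|\partial^\alpha S_{a,j}(0)\|\le C_2\,2^{|\alpha|}|\alpha|!,$$
where we may take $C_2\ge1$.

Put
$$\mu_l=\max\{\varepsilon^{|\alpha|}|\partial^\alpha u_j(0)|:\ |\alpha|\le l,\ j\le k-l\}.$$
For $l<k$, Leibniz's rule gives
$$\mu_{l+1}\le C_2\sum_{i\ge0}(2\varepsilon k)^i\,\mu_l\le2C_2\,\mu_l,$$
because $2\varepsilon k=\delta^2\le\frac12$. Therefore, for $|\alpha|=k$,
$$|\partial^\alpha f(0)|\le(4C_2\delta^{-2}k)^k\,\big(|f(0)|^2+|\kappa|\big)^{1/2}.\tag{8}$$

The constants do not depend on $k$ or on $x_0\in Z$. Since $\alpha!\ge(k/en)^k$, the series converges on a polydisc of uniform size. ∎

*Proof of Theorem B.* By Proposition 3, every formal solution of (5) converges. A smooth local solution equals the sum of its Taylor series, because its scalar components solve an analytic elliptic equation.

The radius in Proposition 3 is uniform along any compact path, and (5) persists under analytic continuation. So every germ of a solution continues along every path. The monodromy theorem gives a global solution, and analyticity gives uniqueness. ∎

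*Proof of Corollary D.* Lift a small ball to the compact universal cover and apply Theorem B. In the Euclidean case we obtain a nonconstant harmonic function on a closed connected manifold, which is impossible. In the spherical case we obtain a nonzero solution of $\Delta u=-ncu$. ∎

## 5. Proof of Theorem C

We may assume that an immersion exists. Minimal submanifolds of $X$ are analytic, so $(M,g)$ is analytic. Fix analytic coordinates centered at $x_0$, and write $\mathbb E=\mathbb R^q$.

Let $\mathcal S$ be the set of solutions of (5), normalized by $f(x_0)=0$ if $c=0$. These maps are locally uniformly bounded. By (8) and the Arzelà–Ascoli theorem, $\mathcal S$ is compact. By Theorem B, it is also the set of all real solutions of countably many polynomial equations in the Taylor coefficients at $x_0$.

We study the same equations over an ordered field $K\supset\mathbb R$. If $f$ and $f+\phi$ are solutions in $K[[x]]^q$, then
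$$L\phi=0,\qquad\ell_f\phi+|d\phi|_g^2=0,$$
where $L=(\Delta+nc)I$ and $\ell_f=2\langle df,d\,\cdot\,\rangle_g$. Lemma 1(i) gives a certificate for $(\Delta,L,\ell_f)$ over $K[[x]]$, and Lemma 2 gives:

> $(*)$ If $f$ has an $m$-certificate, it is the only solution with its $m$-jet over any ordered extension of $K$.

This uses only the equations $\Delta f=-ncf$ and $|df|_g^2=n$. It remains valid when $g$ has coefficients in $K[[x]]$ and $g(0)$ is positive definite.

**Lemma 4.** *The coefficients of a formal solution over an ordered field $K\supset\mathbb R$ generate a finitely generated field extension of $\mathbb R$.*

*Proof.* We first prove a more general statement about transcendence degree. Suppose $g$ has coefficients in an ordered field $F_0$, with $g(0)>0$. Suppose the coefficients of a solution $f$ generate an ordered extension $F$ of $F_0$. We claim that $F/F_0$ has finite transcendence degree.

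Choose $m$ as in $(*)$, and let $F_1$ be generated over $F_0$ by the $m$-jet of $f$. Let $\tau$ be a derivation of $F$ that vanishes on $F_1$. Then $e^{t\tau}:F\to F[[t]]$ is a ring homomorphism fixing $F_1$. Thus $e^{t\tau}f$ is a solution over the ordered field $F((t))$ with the same $m$-jet as $f$.

By $(*)$ it equals $f$, so $\tau=0$. In characteristic zero this means that $F/F_1$ is algebraic, which proves the claim.

Now return to the given solution over $K$. Order $\operatorname{Frac}K[[x]]$ by embedding it in $K((x_1))\cdots((x_n))$. Apply the claim to $f(x+y)$ and $g(x+y)$, regarded as series in $y$, with $F_0=\operatorname{Frac}\mathbb R[[x]]$. It follows that the derivatives of $f$ generate a field of finite transcendence degree over $F_0$.

Let $u$ be a component of $f$, and let $\theta=\sum x_a\partial_a$. There is then a relation
$$G[u]:=G(x,u,\theta u,\dots,\theta^ru)=0,\qquad0\ne G\in\mathbb R[[x]][Y_0,\dots,Y_r].$$
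We finish with an argument of Hurwitz; compare [DL].

Take $G$ of least total degree in $Y$. Then the series $G_j=(\partial G/\partial Y_j)[u]$ are not all zero. Let $\nu$ be their least order of vanishing. Write $G_{j,\nu}$ for the part of $G_j$ of degree $\nu$, and $u_k$ for the part of $u$ of degree $k$.

For $k>\nu$, expand $G[u_{<k}]$ about $u$ and take terms of degree $k+\nu<2k$. This gives
$$\Big(\sum_jk^jG_{j,\nu}\Big)u_k=-\big(G[u_{<k}]\big)_{k+\nu}.$$
For all large $k$, the factor on the left is a nonzero polynomial in $x$. Both it and the right side have coefficients in the field generated over $\mathbb R$ by the coefficients of $u_{<k}$. Hence so does $u_k$. ∎

**Lemma 5.** *Let $A$ be a domain with fraction field $K$. If a finite linear system with entries in $A[[x]]$ is solvable over $K[[x]]$, then it is solvable over $A[1/s][[x]]$ for some nonzero $s\in A$.*

*Proof.* This is the standard-basis division argument. Write the system as $\sum y_iv_i=b$ with $v_i,b\in A[[x]]^r$. Let $W$ be the $K[[x]]$-span of the $v_i$.

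Order the vector monomials first by degree and then lexicographically. The *initial monomial* of a nonzero vector is the least one occurring in it. By Dickson's lemma, there are $w_1,\dots,w_l\in W$ such that every initial monomial of a nonzero element of $W$ is a multiple of the initial monomial of some $w_j$.

By truncating the multipliers at high order and clearing denominators, we may take $w_j\in\sum A[x]v_i$. Let $s$ be the product of their initial coefficients.

Starting from $b$, repeatedly cancel the initial term by a monomial multiple of some $w_j$. All coefficients remain in $A[1/s]$. The remainders stay in $W$ and their initial monomials strictly increase. So the process converges $x$-adically to a solution. ∎

*Proof of Theorem C.* Write $j^k$ for the $k$-jet at $x_0$. Call a subset $\mathcal G\subset\mathcal S$ *good* if, for all large $k$, the set $j^k(\mathcal G)$ is semialgebraic and each element of $\mathcal G$ is determined within $\mathcal S$ by its $k$-jet. Finite unions of good sets are good.

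We show that every ultrafilter $\mathcal U$ on $\mathcal S$ contains a good set. It then follows that $\mathcal S$ is good. Otherwise the complements of the good sets would have the finite intersection property and would lie in a common ultrafilter.

Let $\mathfrak p$ be the ideal of real polynomials in the Taylor coefficients that vanish on some member of $\mathcal U$. Let $A$ be the quotient of the polynomial ring by $\mathfrak p$. It embeds in the ordered field $\mathbb R^{\mathcal S}/\mathcal U$ and carries a tautological formal solution. Let $A_k\subset A$ be the $\mathbb R$-algebra generated by its $k$-jet.

By Lemmas 1 and 5, this solution has an $m$-certificate over $A[1/s][[x]]$ for some $m$ and some $s\ne0$. By Lemma 4, we can choose $k\ge m$ with
$$s\in A_k,\qquad\operatorname{Frac}A=\operatorname{Frac}A_k.$$
After multiplying $s$ by a nonzero element of $A_k$, we may assume that $A_k[1/s]$ is smooth over $\mathbb R$.

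Let $V$ be the set of real points of $A_k[1/s]$. It is a semialgebraic manifold in the space of $k$-jets. Put
$$\mathcal G=\{f\in\mathcal S:j^kf\in V\}.$$
Then $\mathcal G\in\mathcal U$, because $V$ is defined by finitely many equations from $\mathfrak p$ and the condition $s\ne0$.

Every Taylor coefficient is a quotient of elements of $A_k$. By smoothness and irreducibility, each nonzero denominator has a nowhere dense zero set in $V$. By Baire's theorem, the points where none of these countably many denominators vanishes are dense in $V$.

Each such point defines a homomorphism $A\to\mathbb R$. By Theorem B it therefore defines an element of the compact set
$$\mathcal S_{\mathfrak p}=\{f\in\mathcal S:\ \mathfrak p\text{ vanishes at }f\}.$$
Density and compactness give $V\subset j^k(\mathcal S_{\mathfrak p})$.

If $f\in\mathcal S_{\mathfrak p}$ and $j^kf\in V$, evaluation at $f$ is a homomorphism $A[1/s]\to\mathbb R$. It specializes our certificate to an $m$-certificate for $f$. By $(*)$, $f$ is the only element of $\mathcal S$ with its $k$-jet.

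Thus $\mathcal G\subset\mathcal S_{\mathfrak p}$, and $j^k:\mathcal G\to V$ is bijective. It is proper because $\mathcal S$ is compact, so it is a homeomorphism.

Each higher Taylor coefficient is now a continuous function on $V$ that is rational on a dense Zariski-open subset. Its graph is the closure, over $V$, of a semialgebraic set, so it is semialgebraic. Hence $\mathcal G$ is good.

We have shown that, for some $k$, the map $j^k$ is a homeomorphism from $\mathcal S$ onto a compact semialgebraic set. Its dimension is at most $d(n,N)$ by Theorem A.

Two $k$-jets have the same Gram matrix exactly when they differ by an orthogonal transformation of $\mathbb R^q$. By injectivity of $j^k$, this happens exactly when the immersions are congruent. So the Gram matrix embeds the compact space of congruence classes. Its image is a polynomial image of $j^k(\mathcal S)$, hence is semialgebraic of no larger dimension [BCR]. ∎
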